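\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}[corollary]{Lemma}
\newtheorem{proposition}[corollary]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[corollary]{Definition}
\newtheorem{remark}[corollary]{Remark}
\newtheorem{example}[corollary]{Example}

\begin{document}

\title{Lagrangian knots in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction.}

We classify closed Lagrangian surfaces in an arbitrary symplectic
four-manifold up to Lagrangian isotopy and stabilization, and we determine
which groups are fundamental groups of complements of closed Lagrangian
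surfaces in $\R^4$. In particular, such surfaces can be knotted. Apart from
the torus, every closed surface that has a Lagrangian embedding in $\R^4$ has
infinitely many smoothly distinct ones.

All surfaces are closed and connected unless we say otherwise, and they need
not be orientable. Four-manifolds carry their symplectic orientation. A
Lagrangian isotopy is a path of Lagrangian submanifolds, with no condition on
its flux.

Our starting point is a dichotomy found by Cornea and Lalonde \cite{CL}. Their
cluster complex of an oriented, relatively spin Lagrangian is acyclic exactly
when its differential has \emph{free terms}, that is, terms contributed by
holomorphic discs alone. They prove that a displaceable Lagrangian is uniruled
provided that no critical point of intermediate index produces such a term.
The other side of the dichotomy has since turned out to be flexible in high
dimensions \cite{EMu,EEMS,DR1}. On a surface, a free term at a critical point
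of index one requires a disc of Maslov index one, so the lowest-dimensional
instance of that side consists of non-orientable surfaces. We ask how much
rigidity is left there.

The natural test is the problem of Lagrangian knots, which goes back to Arnold
\cite{Ar} and is surveyed in \cite{EP2,PS}: can a Lagrangian surface in $\R^4$
be knotted? For orientable surfaces the known answers are negative. Luttinger
\cite{Lu} excluded many knotted tori, Eliashberg and Polterovich \cite{EP1}
proved that local knots are trivial, and Dimitroglou Rizell, Goodman and Ivrii
\cite{DGI} proved that all Lagrangian tori in $\R^4$ are Lagrangian isotopic.

We show that in the non-orientable case holomorphic curves impose exactly one
relation on the knot group: a disc of Maslov index one forces the meridian to
have order two. Every knot group satisfying this relation occurs. After
stabilization no symplectic information survives at all, and Lagrangian knot
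theory coincides with smooth knot theory.

The idea behind the flexible statements is that, of the two elementary moves
in a regular homotopy of surfaces, one is always available in the Lagrangian
category. A Whitney move needs a disc and is obstructed. A finger move needs
only an arc, and every arc is isotropic. We therefore replace each Whitney
move by finger moves at the two ends of the homotopy, and remove the resulting
double points by Lagrangian surgery.

The tools are classical, but we have not found the results in the literature.
They stop short of an unstable classification: we do not bound the number of
stabilizations, and we prove nothing about Hamiltonian isotopy. The first
section states the results and the other three contain the proofs.

\section{Summary of the constructions and main theorems.}

\subsection{The stable classification.}

Let $e(S)\in\Z$ be the normal Euler number of a surface $S$ embedded in an
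oriented four-manifold. If $S$ is Lagrangian, then
\begin{equation}\label{eq:euler}
e(S)=-\chi(S).
\end{equation}
Let $P_\pm\subset S^4$ be the standard projective planes, with
$e(P_\pm)=\pm2$, and let $T\subset S^4$ be the standard torus. A connected sum
of copies of these is called \emph{unknotted}. Since $T\#P_\pm$ is isotopic to
$P_\pm\#P_+\#P_-$, a non-orientable unknotted surface has the form
$aP_+\#bP_-$ (see \cite{Ka,BS}). Connected sum with it preserves $e+\chi$ if
and only if $a=3b$. We put
\[
U=3P_+\#P_- .
\]

The sum with $U$ has a Lagrangian counterpart. Inside a small ball, push a
finger of a Lagrangian surface $L$ through $L$, and perform Polterovich's
surgery \cite{Po} at the two double points. The result is smoothly isotopic to
$L\#U$. Any surface obtained from $L$ by finitely many such operations is a
\emph{stabilization} of $L$. The precise definition, which involves choices,
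is in \S\ref{subsec:fingers}.

\begin{theorem}\label{thm:stable}
Let $(X,\om)$ be a symplectic four-manifold.
\begin{itemize}
\item[a.] Let $S\subset X$ be a smoothly embedded surface with
$e(S)=-\chi(S)$, and let $N$ be a neighbourhood of $S$. For all large $k$, the
surface $S\#kU$ is smoothly isotopic in $N$ to a Lagrangian surface.
\item[b.] If two Lagrangian surfaces $L_0,L_1\subset X$ are smoothly isotopic,
then some stabilization of $L_0$ is Lagrangian isotopic to some stabilization
of $L_1$.
\end{itemize}
Consequently, forgetting the symplectic form is a bijection from the set of
Lagrangian surfaces, modulo Lagrangian isotopy and stabilization, to the set
of surfaces satisfying \eqref{eq:euler}, modulo smooth isotopy and sums with
$U$.
\end{theorem}

A sum with $P_+$ changes $e+\chi$ by $1$, and a sum with $P_-$ changes it by
$-3$. So every surface in $X$ becomes isotopic to a Lagrangian one after
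standard projective planes are added.

\subsection{Knots in $\R^4$.}

The \emph{group} of a surface $L\subset\R^4$ is $\pi_1(\R^4\setminus L)$.
Unknotted surfaces have group $\Z$ or $\Z/2$.

\begin{definition}
An \emph{involutive Wirtinger presentation} with $r\geq1$ relations is a
presentation
\begin{equation}\label{eq:wirt}
\langle x_1,\dots,x_n\mid x_1^2=\dots=x_n^2=1,\quad
x_{i_k}=w_k\,x_{j_k}\,w_k^{-1}\ \ (1\leq k\leq r)\rangle
\end{equation}
in which the $w_k$ are arbitrary words and the graph on $\{1,\dots,n\}$ with
edges $i_kj_k$ is connected.
\end{definition}

\begin{theorem}\label{thm:groups}
{\rm a.} The meridian of a non-orientable Lagrangian surface $L\subset\R^4$
has order two in the group of $L$.

{\rm b.} A group is the group of a Lagrangian surface in $\R^4$ if and only if
it is infinite cyclic or has an involutive Wirtinger presentation. A
presentation with $r$ relations is realized by a non-orientable Lagrangian
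surface with $\chi=-4r$.
\end{theorem}

Recall that the surfaces which have a Lagrangian embedding in $\R^4$ are the
torus and the non-orientable surfaces with $\chi\in\{-4,-8,\dots\}$
\cite{Gi,Au,Sh,Ne}. Theorem \ref{thm:groups} decides which of them can be
knotted.

\begin{corollary}\label{cor:knots}
A surface has a knotted Lagrangian embedding in $\R^4$ if and only if it is
non-orientable and $\chi\in\{-4,-8,\dots\}$. Each such surface has, for every
odd $m\geq3$, a Lagrangian embedding whose group is dihedral of order $2m$.
\end{corollary}

\begin{proof}
Lagrangian tori are unknotted by \cite[Theorem A]{DGI}. For $m=2l+1$, take
$n=2$ and the relation $x_1=(x_2x_1)^l\,x_2\,(x_2x_1)^{-l}$. Given
$x_1^2=x_2^2=1$, it is equivalent to $(x_2x_1)^m=1$. Repeat it $r$ times to
obtain $\chi=-4r$.
\end{proof}

\subsubsection{Two remarks and an example.}

\begin{example}
The surfaces with $\chi=-4$ in the corollary are easy to describe. Take two
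product tori in disjoint balls. Push a finger of one through the other, along
an arc that winds around their meridians according to the word $(x_2x_1)^l$,
and resolve the two double points. The case $l=0$ is essentially the
construction of \cite{Po}.
\end{example}

\begin{remark}
A Coxeter relation $(xy)^m=1$ between involutions is a conjugation relation,
whatever the parity of $m$. So every Coxeter group of finite rank in which all
reflections are conjugate is the group of a Lagrangian surface. The symmetric
groups are examples. We will see in \S\ref{subsec:kervaire} that every
finitely presented group embeds in the group of a Lagrangian surface.
\end{remark}

\begin{remark}
Theorem \ref{thm:stable}b applies to orientable surfaces too. For instance,
two of Seidel's symplectically knotted spheres \cite{Se} that are smoothly
isotopic have Lagrangian isotopic stabilizations.
\end{remark}

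\subsubsection{Earlier work.}

\

A. The closest result known to us is due to Dimitroglou Rizell \cite{DR2}. He
approximates totally real concordances by Lagrangian concordances with
stabilized Legendrian ends, and obtains knotted Lagrangian concordances and
knotted tori in overtwisted symplectizations. Knotted closed surfaces in
$\R^4$ of uncontrolled genus can presumably be assembled from this and from
Lin's caps \cite{Lin}. In closed four-manifolds, smoothly knotted Lagrangian
tori were found by Vidussi \cite{Vi}.

\

B. Combining the Gromov--Lees theorem with Lagrangian surgery is the standard
way of representing mod $2$ homology classes by non-orientable Lagrangians
\cite{DHL,SS}. Theorem \ref{thm:stable}a adds control of the isotopy class.
Theorem \ref{thm:stable}b is an analogue for Lagrangian surfaces of the theorem
of Fuchs and Tabachnikov on Legendrian knots \cite{FT}. Smooth surfaces up to
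addition of handles are classified in \cite{BS}.

\

C. Performing all finger moves before all Whitney moves is a familiar device
in four-dimensional topology \cite{FQ}. Realizing Wirtinger presentations by
joining unknotted components along arcs goes back to Yajima \cite{Ya}; see also
\cite{Si}. The index count in \S\ref{subsec:disc} follows the argument of
Viterbo and Eliashberg \cite[Theorem 1.7.5]{EGH}, in the form given by
Cieliebak and Mohnke \cite{CM}.

\section{Lagrangian fingers.}

An immersed surface is \emph{generic} if its only singularities are transverse
double points. Isotopies of generic immersions are paths of generic immersions.

\subsection{Smooth preliminaries.}\label{subsec:smooth}

A \emph{guiding arc} for a generic immersion is an embedding
$\kappa:[-a,b]\to X$, with $a>0$ and $b>1$, that meets the surface exactly at
$\kappa(0)$ and $\kappa(1)$. These must be regular points, at which $\kappa$ is
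not tangent to the surface. The two overhanging ends can be taken arbitrarily
short. By general position, a homotopy of disjoint guiding arcs, in which
$\kappa(0)$ and $\kappa(1)$ may slide on the surface, can be perturbed to an
isotopy. A guiding arc is \emph{trivial} if it lies in a ball that meets the
surface in a standard disc.

We use three standard facts; see \cite{Ca}, \cite[Chapter 1]{FQ} and \cite{Ka}.

\begin{itemize}
\item[(S1)] The finger move along a guiding arc depends, up to isotopy, only on
the isotopy class of the arc. It takes place in a ball $B$ around the arc, which
meets the surface in two disjoint discs, and it creates two double points of
opposite signs between these discs. Afterwards the complement of the surface in
$B$ has fundamental group $\Z^2$, generated by the meridians of the two discs.
As these meridians lie in $\p B$, every guiding arc for the new surface can be
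isotoped off $B$.

\item[(S2)] A \emph{kink} is the standard disc with one double point in a ball.
Its complement has fundamental group $\Z$, so guiding arcs can be isotoped off
this ball too. A finger move along a trivial arc amounts to adding two kinks of
opposite signs.

\item[(S3)] To \emph{smooth} a double point, orient its two sheets so that they
meet positively, identify them with $\{\zeta\eta=0\}\subset\C^2$, and replace
them by $\{\zeta\eta=\varepsilon\}$. On the fundamental group of the
complement, this identifies the two meridians. Smoothing a kink adds an
unknotted torus or Klein bottle. (A kink is the trace of the crossing change in
the one-crossing diagram of the unknot. Smoothing replaces the crossing change
by two band moves, through one of the two resolutions of the crossing.)
\end{itemize}

We write $\om_0=dx_1\wedge dy_1+dx_2\wedge dy_2$. With $\zeta=x_1+ix_2$ and
$\eta=y_1-iy_2$ we have $\om_0=\mathrm{Re}(d\zeta\wedge d\eta)$. Polterovich's
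surgery at a double point with sheets $\{y=0\}$ and $\{x=0\}$ is a cut-off of
$\{\zeta\eta=\varepsilon\}$ with $\varepsilon$ real. Smoothly, it is therefore
the operation (S3). It can be performed continuously along a Lagrangian isotopy
of generic immersions, by following each double point with a Darboux chart.

\begin{lemma}\label{lem:trivial}
Let $N$ be a tubular neighbourhood of an embedded surface $S$, and let $S'$ be
obtained from $S$ by adding kinks. Any finite family of disjoint guiding arcs
for $S'$ in $N$ is isotopic in $N$ to a family of trivial arcs, lying in balls
that are disjoint from one another and from the kinks.
\end{lemma}

\begin{proof}
By (S2) we may assume that the arcs avoid the balls containing the kinks. The
space $N\setminus S$ deformation retracts onto the normal circle bundle. So each
arc is homotopic to a path in this bundle, and it can be shrunk by sliding one
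of its ends along the projection of that path to $S$. By general position this
avoids the kinks.
\end{proof}

\subsection{The construction.}\label{subsec:fingers}

In $(\R^4,\om_0)$ consider the segment
$I=\{x_1=x_2=y_2=0,\ -a\leq y_1\leq b\}$ and the two Lagrangian planes
\[
A=\{y_1=y_2=0\},\qquad A'=\{y_1=1,\ x_2=0\}.
\]
Let $L$ be a generic Lagrangian immersion with a guiding arc $\kappa$. A
\emph{chart along $\kappa$} is a germ along $I$ of a symplectic embedding
$\Theta$ into $X$ such that $\Theta|_I=\kappa$ and $\Theta^{-1}(L)=A\cup A'$.

\begin{lemma}\label{lem:chart}
Every guiding arc has a chart. If $\om$, $L$ and $\kappa$ depend smoothly on
$t\in[0,1]$, then any chart given at $t=0$ extends to a smooth family of charts.
\end{lemma}

\begin{proof}
The group $Sp(4,\R)$ acts transitively on pairs consisting of a Lagrangian
plane and a vector outside it, and the stabilizer of a non-zero vector is
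connected. So there is a symplectic frame along $\kappa$ that takes $\p_{y_1}$
to $\dot\kappa$, and takes $A$ and $A'$ to the tangent planes of $L$ at
$\kappa(0)$ and $\kappa(1)$. Extend it to a germ of diffeomorphism $\Theta_0$
with $\Theta_0^{-1}(L)=A\cup A'$.

The closed form $\Theta_0^*\om-\om_0$ vanishes at the points of $I$ and
restricts to zero on $A$ and $A'$. The retraction
$(x_1,y_1,x_2,y_2)\mapsto(sx_1,y_1,sx_2,sy_2)$ preserves both planes. Its
homotopy operator therefore gives a primitive that also vanishes on $I$ and
restricts to zero on $A$ and $A'$. The associated Moser vector field vanishes
on $I$. It is tangent to both planes, because they are Lagrangian for all the
interpolating forms. Its flow corrects $\Theta_0$ to a chart.

All of this can be done with a parameter, and the correction is trivial when
$\Theta_0$ is already symplectic.
\end{proof}

Call a function $g\in C_c^\infty(\R^2)$ \emph{admissible} if $-a<\p_1g<b$ and
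the function $\p_1g(\cdot,0)$ takes the value $1$ at exactly two points,
transversally. Such functions exist, for instance of the form $F(x_1)\rho(x_2)$
with $\rho$ a cut-off function. Put
\[
g^\la(x_1,x_2)=\la^2g(x_1/\la^2,x_2/\la),\qquad 0<\la\leq1 .
\]
This rescaling preserves admissibility, and as $\la\to0$ the part of the graph
of $dg^\la$ over its support enters any neighbourhood of $I$.

\begin{definition}
A \emph{finger} on $L$ is obtained by replacing the sheet $A$, in a chart along
a guiding arc, by the graph of $dg^\la$, with $g$ admissible and $\la$ small.
We write $L+\varphi$ for the resulting Lagrangian immersion. An
\emph{elementary stabilization} of an embedded $L$ is a finger along a trivial
arc, followed by Polterovich surgery at both double points. A
\emph{stabilization} is a finite sequence of elementary ones.
\end{definition}

The Lagrangian isotopy class of $L+\varphi$ does not depend on the small
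parameter $\la$, so a finger can be made as thin as we wish. The new double
points are the two solutions of $x_2=0$, $\p_1g^\la=1$.

Smoothly, $L+\varphi$ is the finger move along $\kappa$. To see this, scale the
$y_2$-coordinate of the graph down to zero, which does not affect its
intersection with $A'$, and then deform $\p_1g^\la$ to a standard bump function.
By (S2), (S3) and \eqref{eq:euler}, an elementary stabilization of $L$ is
smoothly isotopic to $L\#U$.

Lemma \ref{lem:chart} has the following consequence. Given a Lagrangian isotopy
$L_t$ of generic immersions, an isotopy $\kappa_t$ of guiding arcs, and a finger
$\varphi_0$ along $\kappa_0$, there are thin fingers $\varphi_t$ along
$\kappa_t$ such that $L_t+\varphi_t$ is a Lagrangian isotopy. We say that the
finger is \emph{carried along}. Some family $\kappa_t$ always exists, by smooth
isotopy extension, and the symplectic form may depend on $t$.

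\subsection{Regular homotopies.}

A generic path of Lagrangian immersions consists of generic immersions, except
at finitely many times. At each of these two sheets have a single non-degenerate
tangency, at which a pair of double points is born or dies.

\begin{lemma}\label{lem:birth}
If $L_t$ has a birth at $t_0$ and $\delta>0$ is small, then $L_{t_0+\delta}$ is
Lagrangian isotopic to $L_{t_0-\delta}+\varphi$ for some finger $\varphi$.
\end{lemma}

\begin{proof}
Near the tangency choose Darboux coordinates depending on $t$, in a box that
meets only the two sheets concerned, so that one sheet is $\{y_1=x_2=0\}$ and
the other is the graph of $d\phi_t(x)$. The double points in the box correspond
to the zeros of $h_t(x_1)=\p_1\phi_t(x_1,0)$, and the transverse ones to the
simple zeros. At a birth, a non-degenerate extremum of $h_t$ crosses zero.
Translate $x_1$, and change the signs of $x_1$ and $y_1$ if necessary. We may
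then assume that $x_1h_t'(x_1)<0$ for $x_1\neq0$ and that $h_t(0)$ has the sign
of $t-t_0$.

Take $g=F(x_1)\rho(x_2)$ with small compact support, where $0\leq\rho\leq1$ and
$\rho(0)=1$. Require that $F'>0$ and $x_1F''\leq0$ on an interval $(-c,c)$, and
that $F'\leq0$ elsewhere. Take $g$ so small that all graphs below stay well
inside the box. Then choose $\delta$ so that, for $|t-t_0|\leq\delta$, we have
$h_t(0)+F'(0)>0$, and $h_t<0$ outside $(-c,c)$.

For $s\in[0,1]$, the function $h_t+sF'$ is strictly unimodal on $(-c,c)$ and
negative elsewhere. It therefore has exactly two zeros, both simple, whenever
it is positive at $0$. Replace $\phi_t$ by $\phi_t+sg$ and follow the path
\[
(t,s):\quad(t_0+\delta,0)\longrightarrow(t_0+\delta,1)
\longrightarrow(t_0-\delta,1).
\]
This is a Lagrangian isotopy of generic immersions starting at $L_{t_0+\delta}$.

Write $\phi$ and $h$ for $\phi_t$ and $h_t$ at $t=t_0-\delta$, so that $h<0$.
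Continue the isotopy by replacing $g$ with $g^\la$ and letting $\la$ decrease.
The function $h+F'(\cdot/\la^2)$ still has exactly two simple zeros, by the same
unimodality.

Finally, apply the shear $y\mapsto y-d\phi(x)$, followed by the cotangent lift
of $x_1\mapsto-\int_0^{x_1}h$. The two sheets of $L_{t_0-\delta}$ become $A$ and
$A'$. In these coordinates, for suitable $a,b$ and small $\la$, the function
$g^\la$ is admissible and its graph lies in a thin box around $I$. So it defines
a finger.
\end{proof}

\begin{proposition}\label{prop:common}
Let $\om_t$ be a path of symplectic forms on a four-manifold $N$, and let $L_t$
be a generic path of $\om_t$-Lagrangian immersions, with $L_0$ and $L_1$
generic. Then there are systems of disjoint fingers $\Phi$ on $L_0$ and $\Psi$
on $L_1$ such that $L_0+\Phi$ and $L_1+\Psi$ are joined by a path of generic
immersions. These are Lagrangian for the forms $\om_{\tau(s)}$, where $\tau$ is
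a path from $0$ to $1$.

The same statement holds for smooth regular homotopies, with smooth finger
moves and smooth isotopies.
\end{proposition}

\begin{proof}
Write $\simeq$ for the existence of such a path. We show, by induction on the
number of births and deaths before the time $t$, that $L_0+\Phi\simeq L_t+\Psi$
for some $\Phi$ and $\Psi$. Between two events it suffices to carry $\Psi$
along. Let $t_\pm$ be times just after and just before an event, and suppose
that $L_0+\Phi\simeq L_{t_-}+\Psi$.

If the event is a death, Lemma \ref{lem:birth} gives
$L_{t_-}\simeq L_{t_+}+\varphi$. Carry $\Psi$ along this isotopy, and then move
it off the ball of $\varphi$, using (S1). Together with $\varphi$ it forms the
required system on $L_{t_+}$.

If the event is a birth, then $L_{t_+}\simeq L_{t_-}+\varphi$. By general
position of the arcs, and after thinning, $\varphi$ is disjoint from $\Psi$.
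Carry $\Psi$ along this isotopy to a system $\Psi'$ on $L_{t_+}$. Carry
$\varphi$ backwards along $L_0+\Phi\simeq L_{t_-}+\Psi$, and move it off the
balls of $\Phi$, obtaining a finger $\varphi'$ on $L_0$. Then
\[
L_0+\Phi+\varphi'\ \simeq\ L_{t_-}+\Psi+\varphi\ \simeq\ L_{t_+}+\Psi' .
\]

In the smooth case a generic regular homotopy is a sequence of isotopies, finger
moves and their inverses \cite[\S1.6]{FQ}, and the same induction applies.
\end{proof}

\section{Proof of the stable classification.}

We use the theorem of Gromov and Lees \cite{Gr,Lee,EMi} in the following form.
Let $\psi:\Sigma\to X$ be a map of a closed surface such that $\psi^*\om$ is
exact, and suppose that $\psi$ is covered by a bundle monomorphism
$T\Sigma\to TX$ with Lagrangian image. Then $\psi$ is $C^0$-approximated by
Lagrangian immersions. The same holds for paths of such data, relative to
endpoints at which the monomorphism is the differential of the map.

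\subsection{Existence.}

We prove Theorem \ref{thm:stable}a. We may take $N$ to be a tubular
neighbourhood. Replacing $S$ by $S\#U$ and shrinking $N$, we may also assume
that $S$ is non-orientable. Then $H^2(S;\R)=0$, so $\om|_S$ is exact.

Complex vector bundles of rank two over $S$ are classified by $w_2$. Modulo $2$,
\[
w_2(TX)[S]=w_2(S)[S]+w_1(S)^2[S]+e(S)=e(S),\qquad
w_2(TS\otimes\C)[S]=\chi(S).
\]
By \eqref{eq:euler}, $TX|_S\cong TS\otimes\C$. So the inclusion is covered by a
Lagrangian monomorphism, and there is a generic Lagrangian immersion $f:S\to N$
homotopic to it.

The fibre of the bundle of monomorphisms $TS\to TN$ is the Stiefel manifold
$V_{4,2}$, which is simply connected and has $\pi_2=\Z$. Hence the differentials
of $f$ and of the inclusion are homotopic outside a disc, and on that disc they
differ by an integer. Adding a kink changes this integer by $\pm1$, with either
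sign. By the Smale--Hirsch theorem, $f$ is regularly homotopic in $N$ to a
surface $S'$ obtained from $S$ by adding kinks.

By the smooth case of Proposition \ref{prop:common}, $S'$ and $f$ become
isotopic in $N$ after finger moves on both. By Lemma \ref{lem:chart} and (S1),
the moves on $f$ can be taken to be Lagrangian fingers. By Lemma
\ref{lem:trivial} and (S2), the moves on $S'$ only add further kinks. So $S$,
with some kinks added, is isotopic in $N$ to a generic Lagrangian immersion.

Perform Polterovich surgery at all its double points. By (S3) the result is an
embedded Lagrangian surface, isotopic in $N$ to $S\#V$ with $V$ unknotted. Both
$S$ and $S\#V$ satisfy \eqref{eq:euler}, so $V=k_0U$ for some $k_0\geq0$.
Stabilizing gives $S\#kU$ for all $k\geq k_0$. \qed

\subsection{The Maslov defect of an isotopy.}

Let $\psi_t:\Sigma\to X$ be a smooth isotopy between two Lagrangian embeddings.
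Trivialize the complex bundles $\psi_t^*TX$ in the direction of $t$. The
differentials $d\psi_0$ and $d\psi_1$ then give two isomorphisms of
$T\Sigma\otimes\C$ with the same bundle. They differ by an automorphism, and the
determinant of this automorphism defines a class
\[
\nu(\psi)\in H^1(\Sigma;\Z).
\]
For a loop $c$, the integer $2\nu(c)$ is, up to a sign convention, the Maslov
index of the cylinder swept out by $c$, as defined in \cite{CL}. The class $\nu$
is additive under concatenation of isotopies. Since $SU(2)$ is $2$-connected,
$\nu(\psi)=0$ implies that $d\psi_0$ and $d\psi_1$ are joined by a path of
Lagrangian monomorphisms covering $\psi_t$.

\begin{lemma}\label{lem:defect}
If $L_0$ and $L_1$ are smoothly isotopic Lagrangian surfaces, then they have
stabilizations that are joined by a smooth isotopy with $\nu=0$.
\end{lemma}

\begin{proof}
Let $\psi_t$ be an ambient isotopy with $\psi_1(L_0)=L_1$, and let $B$ be a
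small Darboux ball meeting $L_0$ in a Lagrangian disc. We may arrange that
$\psi_1|_B$ is symplectic. Since $GL^+(4,\R)/Sp(4,\R)\simeq S^2$ is simply
connected, after shrinking $B$ we may arrange that $\psi_t|_B$ is symplectic for
all $t$.

Perform two elementary stabilizations of $L_0$ in $B$, and transport them to
$L_1$ by $\psi_1$. Call the results $L_0'$ and $L_1'$. Take the second
stabilization to be a translate of the first, except that its chart is twisted,
along the middle of the arc, by a full rotation of the $(x_2,y_2)$-plane.

Let $\mu$ be the Maslov class of $L_0'\cap B$ in $B$. In each of the two
stabilizations, consider the loop that runs up the finger, crosses one handle,
and returns along the original disc. The Maslov indices of these two loops
differ by $2$. Moreover $\mu$ takes odd values, because $L_0'\cap B$ is
non-orientable. So $\mu$ maps $H_1(L_0'\cap B)$ onto $\Z$.

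Smoothly, $L_0'$ is the sum of $L_0$ with eight standard projective planes in
$B$. Let $E_1,\dots,E_8$ be the corresponding M\"obius bands and $m_1,\dots,m_8$
the Maslov indices of their cores. The cores generate $H_1(L_0'\cap B)$, so the
$m_j$ have greatest common divisor $1$.

The defect $\nu$ of the isotopy $\psi_t|_{L_0'}$ vanishes on $H_1(L_0'\cap B)$.
It is therefore a sum of classes $[\gamma]^*$ dual to co-oriented two-sided
simple closed curves $\gamma$ disjoint from $B$. Fix such a $\gamma$ and an
index $j$. Drag the small ball containing $E_j$ along the surface to $\gamma$,
once around $\gamma$, and back, avoiding the other bands. The tangent and normal
bundles of the surface are trivial along $\gamma$, so the ball can be made to
return by the identity. This is a smooth isotopy from $L_0'$ to itself. The
induced diffeomorphism $\phi$ of $L_0'$ satisfies
\[
\phi_*c-c=\pm(c\cdot\gamma)\,[\p E_j].
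\]

The isotopy is supported in a region with the homotopy type of a graph, over
which $TX$ is trivial. Computing Maslov indices in such a trivialization, we see
that twice its defect takes the value
$\pm(c\cdot\gamma)\,\mu(\p E_j)=\pm2m_j\,(c\cdot\gamma)$ on $c$. So the defect
is $\pm m_j[\gamma]^*$, and both signs occur, since the isotopy can be reversed.

A class that vanishes on $[\p E_j]$ is fixed by $\phi^*$. Hence preceding
$\psi_t$ by this isotopy changes $\nu$ by $\pm m_j[\gamma]^*$. As the $m_j$ are
coprime, finitely many such steps make $\nu$ zero.
\end{proof}

\subsection{Uniqueness.}

We prove Theorem \ref{thm:stable}b. By Lemma \ref{lem:defect} we may assume that
$L_0$ and $L_1$ are joined by an ambient isotopy $\psi_t$ with $\nu=0$. Let $N$
be a tubular neighbourhood of $L_0$, and put $\om_t=\psi_t^*\om$ on $N$. The
zero section is Lagrangian for $\om_0$ and for $\om_1$, and the restriction of
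every $\om_t$ to it is exact.

By the parametric Gromov--Lees theorem there is a path of $\om_t$-Lagrangian
immersions in $N$ that starts and ends at the zero section. Perturb it to be
generic, and apply Proposition \ref{prop:common}. We obtain two systems of
fingers on the zero section, $\Phi$ for $\om_0$ and $\Psi$ for $\om_1$, joined
by a path of generic $\om_{\tau(s)}$-Lagrangian immersions. By Lemma
\ref{lem:trivial}, we can carry the fingers of each system to fingers along
trivial arcs in disjoint balls.

Push the path forward by $\psi_{\tau(s)}$. It becomes a Lagrangian isotopy of
generic immersions in $(X,\om)$, from $L_0$ with trivial fingers to $L_1$ with
trivial fingers. Polterovich surgery at all double points, performed
continuously along this isotopy, gives a Lagrangian isotopy between a
stabilization of $L_0$ and a stabilization of $L_1$.

The last assertion of the theorem follows from a and b, because an elementary
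stabilization is smoothly a sum with $U$. \qed

\section{Knot groups, with some comments.}

\subsection{A disc of Maslov index one.}\label{subsec:disc}

We prove Theorem \ref{thm:groups}a. By \cite{Au,Sh,Ne}, $\chi(L)<0$, so $L$ has
a hyperbolic metric. Its closed geodesics are non-contractible and
non-degenerate, and have Morse index zero. Place $L$ in a large ball inside
$\C P^2$. By van Kampen's theorem,
$\pi_1(\C P^2\setminus L)=\pi_1(\R^4\setminus L)$.

Stretch the neck along the unit cotangent bundle $S^*L$, using generic almost
complex structures on $\C P^2\setminus L$ and on $T^*L$. For a punctured
holomorphic sphere $u$, let $\chi(u)$ be the Euler characteristic of its domain.
If $u$ lies in $\C P^2\setminus L$, it compactifies to a surface with boundary
on $L$, and we let $\mu(u)$ be the Maslov index of that surface. Because the
Morse indices vanish, the index formulas of \cite{CM} become
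\[
\mathrm{ind}(u)=\mu(u)-\chi(u)\ \text{ in }\C P^2\setminus L,\qquad
\mathrm{ind}(u)=-\chi(u)\ \text{ in }T^*L .
\]
Simple curves have non-negative index. A simple curve through a generic point
$p$ of the disc bundle of $L$ has index at least $2$. If $u$ is a $d$-fold cover
of $v$, then $\chi(u)\leq d\chi(v)$ and, in $\C P^2\setminus L$,
$\mu(u)=d\mu(v)$. So multiple covers obey the same inequalities:
\begin{equation}\label{eq:index}
\mu(u)\geq\chi(u)\ \text{ in }\C P^2\setminus L,\qquad
\chi(u)\leq-2\ \text{ if $u$ passes through }p .
\end{equation}

For each length of the neck, take a holomorphic line through $p$. By the
compactness theorem \cite{BEHWZ}, a subsequence converges to a holomorphic
building of genus zero. The Euler characteristics of its non-constant components
add up to at least $2$. Below the top level there are no closed components, by
exactness, and no planes, since closed geodesics are not contractible. So these
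lower components have $\chi\leq0$, and the one through $p$ has $\chi\leq-2$.
Summing over the components of the top level, we get
\[
\sum\chi(u)\geq4,\qquad\sum\mu(u)=2c_1(\text{line})=6 .
\]

Suppose that no plane of the top level has $\mu=1$. Then $\mu(u)\geq2\chi(u)$
for every component of that level. For planes, and for components with
$\chi\leq0$, this follows from \eqref{eq:index}. For closed spheres it holds
because $\mu\geq6$. Summing gives $6\geq8$, which is absurd.

So $\C P^2\setminus L$ contains a plane of Maslov index one. As this index is
odd, the plane is asymptotic to a Reeb orbit $\gamma\subset S^*L$ lying over an
orientation-reversing geodesic. The meridian $m$ is the fibre of $S^*L\to L$,
and $\gamma m\gamma^{-1}=m^{-1}$ in $\pi_1(S^*L)$. The plane makes $\gamma$
trivial in $\pi_1(\C P^2\setminus L)$, so $m^2=1$ there. Finally $m\neq1$,
since it generates $H_1(\R^4\setminus L)=\Z/2$. \qed

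\subsection{Realizing presentations.}

We prove Theorem \ref{thm:groups}b. An orientable Lagrangian surface in $\R^4$
is a torus, and its group is $\Z$ by \cite[Theorem A]{DGI}.

Let $L$ be non-orientable. A diagram of $L$ gives a finite presentation of its
group whose generators are meridians and whose relations have the form
$x_i=wx_j^{\pm1}w^{-1}$ \cite{Ka}. By part a we may add the relations $x_i^2=1$
and drop the signs. All meridians are now conjugate, so we may also add
relations that make the graph connected. This gives a presentation
\eqref{eq:wirt}.

The converse rests on the following computation.

\begin{lemma}\label{lem:relation}
Let $L$ be an embedded, possibly disconnected, Lagrangian surface with a guiding
arc $\kappa$. Let $m$ and $m'$ be the meridians at $\kappa(0)$ and $\kappa(1)$,
based by means of $\kappa$. Attach a finger along $\kappa$ and perform surgery
at both double points. This lowers $\chi$ by $4$, and changes the fundamental
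group of the complement by adding the relations $m=m'$ and $m^2=1$.
\end{lemma}

\begin{proof}
Each surgery replaces two discs by an annulus, and so lowers $\chi$ by $2$. Let
$B$ be the ball of (S1). Originally $\pi_1(\p B\setminus L)\to\pi_1(B\setminus
L)$ is an isomorphism of free groups on $m$ and $m'$. After the finger is
attached, the group of the complement in $B$ is $\Z m\oplus\Z m'$. The two
double points have opposite signs, so by (S3) one surgery kills $m-m'$ and the
other kills $m+m'$. Now apply van Kampen's theorem.
\end{proof}

Given a presentation \eqref{eq:wirt}, take $n$ product tori in disjoint balls.
The fundamental group of their complement is free on meridians $x_1,\dots,x_n$.
For each $k$, choose a guiding arc from the torus $i_k$ to the torus $j_k$ whose
two meridians, based by means of the arc, are simultaneously conjugate to
$x_{i_k}$ and $w_kx_{j_k}w_k^{-1}$. Choose these arcs to be disjoint, and apply
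Lemma \ref{lem:relation} to each of them.

The graph is connected and has at least one edge. So the resulting Lagrangian
surface is connected, and every $x_i$ becomes an involution. Its group is
\eqref{eq:wirt} and its Euler characteristic is $-4r$. It is non-orientable,
because the first homology of its complement is $\Z/2$. \qed

\subsection{Large groups.}\label{subsec:kervaire}

The next statement parallels Kervaire's characterization of the groups of
high-dimensional knots. The central extension in its proof is the Wirtinger
approximation of \cite{Si}.

\begin{corollary}
Let $G$ be a finitely presented group that is normally generated by an
involution $x$, with $H_1(G)=\Z/2$ and $H_2(G)=0$. Then $G$ is the group of a
Lagrangian surface in $\R^4$. In particular, every finitely presented group
embeds in the group of some Lagrangian surface in $\R^4$, and there are
Lagrangian surfaces whose groups have unsolvable word problem.
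\end{corollary}

\begin{proof}
Choose generators $x_1=x,x_2,\dots,x_n$ of $G$ that are conjugate to $x$, and
words $w_i$ in them with $x_i=w_ix_1w_i^{-1}$. These relations, together with
$x_i^2=1$, present a group $W$ that maps onto $G$. The kernel is normally
generated by finitely many words $r_j$. Add the relations $x_i=r_jx_ir_j^{-1}$
for all $i$ and $j$. We obtain an involutive Wirtinger presentation of a central
extension $Z\to\tilde G\to G$. The sequence
\[
H_2(G)\to Z\to H_1(\tilde G)\to H_1(G)
\]
is exact and its last map is an isomorphism. So $Z=0$, and Theorem
\ref{thm:groups}b applies.

Any finitely presented group embeds in a finitely presented acyclic group $P$
\cite{BDH}. The wreath product $G=(P\times P)\rtimes\Z/2$ has the homology of
$\Z/2$. The normal closure of the involution that exchanges the two factors
contains all elements $(p,p^{-1})$, hence all $([p,q],1)$. As $P$ is perfect,
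this normal closure is all of $G$.
\end{proof}

\

{\bf Final comment.} What Theorem \ref{thm:stable} leaves open is quantitative.
To a smooth surface $S\subset\R^4$ satisfying \eqref{eq:euler} it assigns a
finite number, the least $k$ for which $S\#kU$ is isotopic to a Lagrangian. This
number is positive for knotted tori, by \cite{DGI}, and for non-orientable
surfaces whose meridian does not have order two, by Theorem \ref{thm:groups}a.
We do not know whether it is bounded independently of $S$. A uniform bound would
be a four-dimensional counterpart of the $h$-principle of Eliashberg and Murphy
\cite{EMu}. The absence of one would reveal a kind of rigidity that persists in
the presence of free terms.

\begin{thebibliography}{BEHWZ}

\bibitem[Ar]{Ar} V. I. Arnold, \emph{First steps in symplectic topology},
Russian Math. Surveys 41 (1986), no. 6, 1--21.

\bibitem[Au]{Au} M. Audin, \emph{Quelques remarques sur les surfaces
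lagrangiennes de Givental}, J. Geom. Phys. 7 (1990), 583--598.

\bibitem[BDH]{BDH} G. Baumslag, E. Dyer, A. Heller, \emph{The topology of
discrete groups}, J. Pure Appl. Algebra 16 (1980), 1--47.

\bibitem[BS]{BS} R. \.I. Baykur, N. Sunukjian, \emph{Knotted surfaces in
4-manifolds and stabilizations}, J. Topol. 9 (2016), 215--231.

\bibitem[BEHWZ]{BEHWZ} F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki,
E. Zehnder, \emph{Compactness results in symplectic field theory}, Geom. Topol.
7 (2003), 799--888.

\bibitem[Ca]{Ca} A. Casson, \emph{Three lectures on new infinite constructions
in 4-dimensional manifolds}, in: \`A la recherche de la topologie perdue,
Birkh\"auser, 1986.

\bibitem[CM]{CM} K. Cieliebak, K. Mohnke, \emph{Punctured holomorphic curves and
Lagrangian embeddings}, Invent. Math. 212 (2018), 213--295.

\bibitem[CL]{CL} O. Cornea, F. Lalonde, \emph{Cluster homology}, arXiv preprint,
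2005.

\bibitem[DHL]{DHL} B. Dai, C.-I. Ho, T.-J. Li, \emph{Nonorientable Lagrangian
surfaces in rational 4-manifolds}, Algebr. Geom. Topol. 19 (2019), 2837--2854.

\bibitem[DR1]{DR1} G. Dimitroglou Rizell, \emph{Exact Lagrangian caps and
non-uniruled Lagrangian submanifolds}, Ark. Mat. 53 (2015), 37--64.

\bibitem[DR2]{DR2} G. Dimitroglou Rizell, \emph{Lagrangian approximation of
totally real concordances}, arXiv preprint, 2024.

\bibitem[DGI]{DGI} G. Dimitroglou Rizell, E. Goodman, A. Ivrii, \emph{Lagrangian
isotopy of tori in $S^2\times S^2$ and $\C P^2$}, Geom. Funct. Anal. 26 (2016),
1297--1358.

\bibitem[EEMS]{EEMS} T. Ekholm, Y. Eliashberg, E. Murphy, I. Smith,
\emph{Constructing exact Lagrangian immersions with few double points}, Geom.
Funct. Anal. 23 (2013), 1772--1803.

\bibitem[EGH]{EGH} Y. Eliashberg, A. Givental, H. Hofer, \emph{Introduction to
symplectic field theory}, Geom. Funct. Anal., Special Volume (2000), 560--673.

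\bibitem[EMi]{EMi} Y. Eliashberg, N. Mishachev, \emph{Introduction to the
$h$-principle}, Amer. Math. Soc., 2002.

\bibitem[EMu]{EMu} Y. Eliashberg, E. Murphy, \emph{Lagrangian caps}, Geom.
Funct. Anal. 23 (2013), 1483--1514.

\bibitem[EP1]{EP1} Y. Eliashberg, L. Polterovich, \emph{Local Lagrangian 2-knots
are trivial}, Ann. of Math. 144 (1996), 61--76.

\bibitem[EP2]{EP2} Y. Eliashberg, L. Polterovich, \emph{The problem of
Lagrangian knots in four-manifolds}, in: Geometric topology (Athens, GA, 1993),
Amer. Math. Soc., 1997, 313--327.

\bibitem[FQ]{FQ} M. Freedman, F. Quinn, \emph{Topology of 4-manifolds},
Princeton Univ. Press, 1990.

\bibitem[FT]{FT} D. Fuchs, S. Tabachnikov, \emph{Invariants of Legendrian and
transverse knots in the standard contact space}, Topology 36 (1997), 1025--1053.

\bibitem[Gi]{Gi} A. Givental, \emph{Lagrangian imbeddings of surfaces and the
open Whitney umbrella}, Funct. Anal. Appl. 20 (1986), 197--203.

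\bibitem[Gr]{Gr} M. Gromov, \emph{Partial differential relations}, Springer,
1986.

\bibitem[Ka]{Ka} S. Kamada, \emph{Surface-knots in 4-space}, Springer, 2017.

\bibitem[Lee]{Lee} J. A. Lees, \emph{On the classification of Lagrange
immersions}, Duke Math. J. 43 (1976), 217--224.

\bibitem[Lin]{Lin} F. Lin, \emph{Exact Lagrangian caps of Legendrian knots},
J. Symplectic Geom. 14 (2016), 269--295.

\bibitem[Lu]{Lu} K. Luttinger, \emph{Lagrangian tori in $\R^4$}, J. Differential
Geom. 42 (1995), 220--228.

\bibitem[Ne]{Ne} S. Nemirovski, \emph{Lagrangian Klein bottles in $\R^{2n}$},
Geom. Funct. Anal. 19 (2009), 902--909.

\bibitem[Po]{Po} L. Polterovich, \emph{The surgery of Lagrange submanifolds},
Geom. Funct. Anal. 1 (1991), 198--210.

\bibitem[PS]{PS} L. Polterovich, F. Schlenk, \emph{Lagrangian knots and unknots
-- an essay}, with an appendix by G. Dimitroglou Rizell, arXiv:2406.15967.

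\bibitem[Se]{Se} P. Seidel, \emph{Lagrangian two-spheres can be symplectically
knotted}, J. Differential Geom. 52 (1999), 145--171.

\bibitem[Sh]{Sh} V. Shevchishin, \emph{Lagrangian embeddings of the Klein bottle
and combinatorial properties of mapping class groups}, Izv. Math. 73 (2009),
797--859.

\bibitem[SS]{SS} V. Shevchishin, G. Smirnov, \emph{Symplectic triangle
inequality}, Proc. Amer. Math. Soc. 148 (2020), 1389--1397.

\bibitem[Si]{Si} J. Simon, \emph{Wirtinger approximations and the knot groups of
$F^n$ in $S^{n+2}$}, Pacific J. Math. 90 (1980), 177--190.

\bibitem[Vi]{Vi} S. Vidussi, \emph{Lagrangian surfaces in a fixed homology class:
existence of knotted Lagrangian tori}, J. Differential Geom. 74 (2006), 507--522.

\bibitem[Ya]{Ya} T. Yajima, \emph{On a characterization of knot groups of some
spheres in $R^4$}, Osaka J. Math. 6 (1969), 435--446.

\end{thebibliography}

\end{document}
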